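\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\dist}{\operatorname{dist}}
\title{Divergence of ergodic averages along perturbed powers in $L^{1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the pointwise ergodic theorem along $\fl{n^2+\sqrt n}$, which
holds in $L^2$, fails in $L^1$. More generally, let
$a_n=\fl{\alpha n^d+\rho(n)}$, where $\alpha>0$, $d\ge2$ is an integer,
$\rho'(x)$ decreases to $0$ and $x\rho'(x)$ increases to $\infty$. Then every
non-atomic ergodic system carries an integrable $f\ge0$ with
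$$\limsup_{N\to\infty}\frac1N\sum_{n=1}^Nf(\tau^{a_n}x)=\infty
\quad\text{for a.e. }x.$$
For $\rho(x)=x^\gamma$, $0<\gamma<1$, one can require in addition that
$\int\Phi(f)<\infty$, for any given $\Phi(u)=o(u\log\log u)$.

In particular, the passage to a subsequence of the averages in LaVictoire's
$L^1$ theorem for perturbed squares is necessary.
\end{abstract}

\section{Introduction}

Let $\tau$ be an invertible measure preserving transformation of a Lebesgue
probability space $(X,\mathcal A,\mu)$. For a sequence of integers $(a_n)$ put
\begin{equation}\label{avg}
\mathcal M_Nf(x)=\frac1N\sum_{n=1}^Nf(\tau^{a_n}x).
\end{equation}
The sequence is \emph{$L^p$-good} if these averages converge a.e.\ for every
such system and every $f\in L^p$. Bourgain \cite{Bo} proved that the powers
$n^d$ are $L^p$-good for $p>1$. They are not $L^1$-good, by Buczolich and
Mauldin \cite{BM} for $d=2$ and by LaVictoire \cite{L1} for all $d\ge2$. These
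counterexamples rest on the uneven distribution of powers in residue classes.

A smooth perturbation removes this unevenness. The sequence $\fl{n^2+\sqrt n}$
is uniformly distributed modulo every integer, and it is $L^2$-good by the work
of Boshernitzan, Kolesnik, Quas and Wierdl \cite{BKQW}. In \cite{L2} LaVictoire
showed that for suitable slowly growing $\rho$ a fixed subsequence of the
averages along $n^2+\fl{\rho(n)}$ converges a.e.\ for every $f\in L^1$. For
the squares no such subsequence exists \cite{L1}. This left open whether the
perturbed sequences themselves are $L^1$-good.

Several other sparse, well distributed sequences are $L^1$-good. This is true
of $\fl{n^c}$ for $c>1$ close to $1$ \cite{UZ,Mi,KS}, of Christ's sequences of
polynomial growth \cite{Ch}, and of random sequences of subquadratic \cite{L0}
and quadratic \cite{BCK} growth.

We show that the answer for perturbed powers is negative. Throughout, $d\ge2$
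is an integer and $\rho:[1,\infty)\to\R$. We assume that for large $x$ the
function $\rho$ is $C^1$ and
\begin{equation}\label{H}
\rho'(x)\text{ decreases to }0,\qquad x\rho'(x)\text{ increases to }\infty.
\end{equation}
Then $\fl{\alpha n^d+\rho(n)}$ is not $L^1$-good for any $\alpha>0$. If
moreover
\begin{equation}\label{P}
x^{\varepsilon-1}\le\rho'(x)\le x^{-\varepsilon}
\quad\text{for some $\varepsilon>0$ and all large $x$,}
\end{equation}
then divergence occurs in every class $\Phi(L)$ with $\Phi(u)=o(u\log\log u)$.
Both statements are in Theorem \ref{main}. We do not know whether convergence
holds in $L\log\log L$. This is the class in which Seeger, Tao and Wright
\cite{STW} proved their endpoint bound for the maximal function along the
parabola.

The idea is that the arithmetic of the powers survives on short intervals.
Modulo a suitable $q$ the powers leave long gaps, and the perturbation moves
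slowly inside these gaps. The averages therefore imitate averages along the
plane curve $(z,\rho(z^{1/d}))$. At different scales this curve has disjoint
sets of tangent directions. We construct a set of Besicovitch type whose
projection in the tangent direction at $z$ has size proportional to $1/z$.
This exactly offsets the normalization of the averages, so that the same mass
produces averages of the same height at many scales.

\section{Preliminary results}

We write $\#E$ for cardinality and $|E|$ for Lebesgue measure. The use of
sparse sets of power residues goes back to \cite{BM,L1}. We need only the
following fact about them.

\begin{lemma}\label{res}
For every sufficiently large integer $D$ there are integers $q,\kappa\ge1$ and
a set $\Lambda\subset\Z/q\Z$ with these properties.
\begin{enumerate}
\item[(a)] $D<q\le\exp(C\log^2D)$, where $C$ is an absolute constant.
\item[(b)] For $u\in\Lambda$ the congruence $n^d\equiv u\pmod q$ has $\kappa$
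solutions modulo $q$.
\item[(c)] If $V$ is contained in a set of $D$ consecutive integers, then
$\Lambda-V$ has at least $q\,\#V/(10\kappa)$ elements in $\Z/q\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=\lceil\log D/\log d\rceil$ and $\kappa=d^r\ge D$. By the prime number
theorem for arithmetic progressions, we can choose $r$ distinct primes
$p\equiv1\pmod d$ in $(D,2D]$. Let $q$ be their product and let $\Lambda$ be
the set of $d$-th powers of units modulo $q$. Then (a) and (b) hold, and
$\#\Lambda=\phi(q)/\kappa\ge q/(2\kappa)$ for large $D$.

Let $0<|v|<D$ and $p\mid q$. By the classical bound for Jacobi sums
\cite[Chapter 8]{IR}, the congruence $x^d-y^d\equiv v\pmod p$ has at most
$p+(d-1)^2\sqrt p$ solutions. The Chinese remainder theorem now gives
$$\#\big(\Lambda\cap(\Lambda+v)\big)\le
\frac q{\kappa^2}\Big(1+\frac{d^2}{\sqrt D}\Big)^r\le\frac{2q}{\kappa^2}
\le\frac{4\,\#\Lambda}{\kappa}.$$
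Since $\#V\le\kappa$, the function $\sum_{v\in V}\chi_{\Lambda-v}$ has sum
$\#V\,\#\Lambda$ and sum of squares at most $5\,\#V\,\#\Lambda$. By the
Cauchy--Schwarz inequality its support has at least $\#V\,\#\Lambda/5$
elements.
\end{proof}

Next we use the binary digit construction of Besicovitch sets, as in Sawyer
\cite{Sa} and Keich \cite{Ke}, but with unevenly spaced parameters. Part (b)
of the next lemma is an $L^2$ estimate of the kind introduced by C\'ordoba
\cite{Co}. Given $\beta:[0,1)\to\R$, $t\in\R$ and $v\in\Z$, we put
\begin{equation}\label{proj}
\pi_t(x)=tx-\beta(x),\qquad w_t(v)=\big|\{x\in[0,1):\fl{\pi_t(x)}=v\}\big|.
\end{equation}

\begin{lemma}\label{dig}
Let $t_0>t_1>\dots>t_m>0$, and suppose that the gaps $g_j=t_{j-1}-t_j$ satisfy
$g_1\ge\dots\ge g_m\ge2^m$. Put $t_j=t_m$ for $j>m$, and let
$$\beta(x)=\sum_{j\ge1}\epsilon_j(x)2^{-j}t_j,$$
where $\epsilon_j(x)$ are the binary digits of $x$ (not ending in an infinite
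string of ones).
\begin{enumerate}
\item[(a)] If $1\le j\le m$ and $t_j\le t\le t_{j-1}$, then $w_t$ is supported
on at most $3g_j$ integers.
\item[(b)] If $J=(a,b]$ with $2t_m\le a<b\le4a$, then
$$\int_J\sum_vw_t(v)^2\,dt\le
6+6\sum_{j=1}^m\min\Big(1,\frac{g_j}{\dist(t_j,J)}\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\pi_t(x)=\sum_l\epsilon_l(x)2^{-l}(t-t_l)$. In the situation of (a),
$0\le t-t_l\le(l-j+1)g_j$ for $l\ge j$. Once the first $j-1$ digits are fixed,
$\pi_t(x)$ is therefore confined to an interval of length $2^{2-j}g_j$. So
$\fl{\pi_t}$ takes at most $2^{j-1}(2^{2-j}g_j+2)\le3g_j$ values.

For (b), let $x,x'$ be independent and uniformly distributed in $[0,1)$. Then
$\sum_vw_t(v)^2$ is at most the probability of the event
\begin{equation}\label{close}
|\pi_t(x)-\pi_t(x')|<1.
\end{equation}
With probability $2^{-j}$ the digits of $x$ and $x'$ first differ at place
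$j$. Condition on this, and assume by symmetry that $x>x'$. Then
$x-x'=2^{-j}u$, where $u$ has density $\min(u,2-u)\le u$ on $(0,2)$, and
$$\pi_t(x)-\pi_t(x')=2^{-j}u\,(t-t_j)
+\sum_{l>j}\big(\epsilon_l(x)-\epsilon_l(x')\big)2^{-l}(t_j-t_l).$$

Suppose that $j\le m$. The last sum does not depend on $t$, and its absolute
value is at most $2^{1-j}g_j$. Hence the numbers $t$ satisfying \eqref{close}
form an interval of length $2^{j+1}/u$, on which
$|t-t_j|\le(2g_j+2^j)/u\le3g_j/u$. This interval can meet $J$ only if
$u\le u_j:=\min(2,3g_j/\dist(t_j,J))$. The contribution of $j$ to the integral
is thus at most
$$2^{-j}\int_0^{u_j}\frac{2^{j+1}}u\,u\,du=2u_j
\le6\min\Big(1,\frac{g_j}{\dist(t_j,J)}\Big).$$

If $j>m$, then $\pi_t(x)-\pi_t(x')=(t-t_m)(x-x')$. For $t\in J$ all such $j$
together contribute at most $2/(t-t_m)\le4/t$ to the probability of
\eqref{close}. Finally, $\int_J4\,dt/t\le4\log4<6$.
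\end{proof}

We now prescribe the size of the projections on $K$ separate ranges of
directions. For an integer $K\ge8$ we set
\begin{equation}\label{par}
G=4^K2^{4^K},\qquad G_i=4^{-i}G,\qquad B=KG,
\end{equation}
and we call the intervals $[b/B,(b+1)/B)$, $b=0,\dots,B-1$, \emph{blocks}.

\begin{lemma}\label{kak}
Suppose that $T_0=B$ and $T_i/4\le T_{i+1}\le T_i/2$ for all $i\ge0$, and put
$J_i=(T_{i+1},T_i]$. There is a function $\beta:[0,1)\to\R$, affine with slope
in $[0,B]$ on each block, with the following property. For $0\le i<K$ there is
a Borel set $H_i\subset J_i$ with $|H_i|\ge T_i/4$, such that for $t\in H_i$
the set
$$V_t=\Big\{v\in\Z:\ w_t(v)\ge\frac1{24G_i}\Big\}$$
is contained in $[-B,B)$ and has at least $G_i/3200$ elements.
\end{lemma}

\begin{proof}
Put $\nu_l=T_l/G_l$. Then $\nu_0=K\ge8$ and $\nu_l\le\nu_{l+1}\le2\nu_l$. Start
from $t_0=T_0$. Whenever $t_{j-1}\in J_l$ with $l\le K$, set
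$t_j=t_{j-1}-G_l$ and say that $j$ has type $l$. Stop at the first $m$ with
$t_m\le T_{K+1}$. If $j$ has type $l$, then
\begin{equation}\label{land}
T_l\ge t_j>T_{l+1}-T_l/8\ge T_{l+1}/2\ge T_{l+2}.
\end{equation}
There are at most $\frac34\nu_l+1\le\nu_l$ indices of type $l$, so
$m\le2^{K+1}K\le4^K$. The gaps are non-increasing and are at least
$G_K\ge2^m$. Let $\beta$ be the function of Lemma \ref{dig}. Since $2^m$
divides $B$, it is affine with slope $t_m$ on each block. Also $|\pi_t|<B$ for
$0<t\le B$, which gives $V_t\subset[-B,B)$.

Fix $i<K$. If $t\in J_i$ and $t_j<t\le t_{j-1}$, then by \eqref{land} the type
of $j$ is $i$ or $i-1$. By Lemma \ref{dig}(a), $w_t$ is supported on at most
$12G_i$ integers, and so
\begin{equation}\label{half}
\sum_{v\in V_t}w_t(v)\ge\tfrac12.
\end{equation}

Since $2t_m\le T_K\le T_{i+1}$, Lemma \ref{dig}(b) applies to $J_i$. At most
$9\nu_i$ indices have a type $l$ with $|l-i|\le2$. If $j$ has type $l\le i-3$,
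then \eqref{land} and $T_i\le T_{l+1}/4$ give
$\dist(t_j,J_i)\ge T_{l+1}/4\ge T_l/16$. If $j$ has type $l\ge i+3$, then
$\dist(t_j,J_i)\ge T_{i+1}-T_l\ge T_l$. So each type with $|l-i|\ge3$
contributes at most $16\nu_lG_l/T_l=16$ to the sum, and
$$\int_{J_i}\sum_vw_t(v)^2\,dt\le6+6\big(9\nu_i+16(K+1)\big)
\le200\,\frac{T_i}{G_i}.$$
Let $H_i$ be the set of $t\in J_i$ with $\sum_vw_t(v)^2\le800/G_i$. As
$|J_i|\ge T_i/2$, Chebyshev's inequality gives $|H_i|\ge T_i/4$. For
$t\in H_i$, \eqref{half} and the Cauchy--Schwarz inequality give
$\frac14\le800\,\#V_t/G_i$.
\end{proof}

For functions on the integers we use the averages
$$M_N\varphi(y)=\frac1N\sum_{n=1}^N\varphi(y-a_n),\qquad y\in\Z.$$
The last lemma is a form of the standard transference of counterexamples, see
\cite{RW}.

\begin{lemma}\label{tr}
Suppose that $E,F\subset\Z$ are finite and nonempty, and that
$\sup_NM_N\chi_F\ge\lambda$ on $E$. If $(X,\mathcal A,\mu,\tau)$ is ergodic and
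non-atomic, then for every $s\ge1$ there is $U\in\mathcal A$ with
$$\mu(U)\le3s\,\frac{\#F}{\#E},\qquad
\mu\Big\{x:\sup_N\mathcal M_N\chi_U(x)<\lambda\Big\}\le6e^{-s}.$$
\end{lemma}

\begin{proof}
If $s\ge\#E$, take $U=X$. Otherwise consider the partition of $X$ into the
levels of a high Rokhlin tower and a small remainder. We can arrange that,
outside a set of $x$ of measure $e^{-s}$, the points $\tau^yx$, $y\in E$, lie
in distinct cells. Let $S$ be a random union of cells, each included
independently with probability $s/\#E$. Put
$S'=X\setminus\bigcup_{y\in E}\tau^{-y}S$. The expectation of $\mu(S)$ is
$s/\#E$, and that of $\mu(S')$ is at most $2e^{-s}$. By Markov's inequality
some choice has $\mu(S)\le3s/\#E$ and $\mu(S')\le6e^{-s}$.

Let $U=\bigcup_{k\in F}\tau^{-k}S$. If $\tau^yx\in S$ and $y-a_n\in F$, then
$\tau^{a_n}x\in U$. Hence $\mathcal M_N\chi_U(x)\ge M_N\chi_F(y)$ whenever
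$\tau^yx\in S$, and the lemma follows.
\end{proof}

\section{Main result}

In this section the positive constants $c$ and $C$ depend only on $d$,
$\alpha$ and $\rho$.

\begin{theorem}\label{main}
Let $d\ge2$ be an integer, let $\alpha>0$, let $\rho$ satisfy \eqref{H}, and
put $a_n=\fl{\alpha n^d+\rho(n)}$. Let $(X,\mathcal A,\mu,\tau)$ be ergodic and
non-atomic.
\begin{enumerate}
\item[(i)] There is a nonnegative $f\in L^1(X)$ such that
$$\limsup_{N\to\infty}\mathcal M_Nf(x)=\infty\quad\text{for $\mu$ a.e. }x.$$
\item[(ii)] Suppose that \eqref{P} also holds. If
$\Phi:[0,\infty)\to[0,\infty)$ is non-decreasing, $\Phi(0)=0$ and
$\Phi(u)=o(u\log\log u)$ as $u\to\infty$, then $f$ can be chosen with
$\int_X\Phi(f)\,d\mu<\infty$.
\end{enumerate}
\end{theorem}

We deduce the theorem from the following failure of the weak type $(1,1)$
inequality on the integers.

\begin{proposition}\label{prop}
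Let $(a_n)$ be as in Theorem \ref{main}. For every large integer $K$ there are
nonempty finite sets $E,F\subset\Z$ and $\lambda>0$ such that
\begin{equation}\label{goal}
\sup_NM_N\chi_F\ge\lambda\ \text{ on }E,\qquad\lambda\,\#E\ge cK\,\#F.
\end{equation}
If \eqref{P} holds, one can also have $1/\lambda\le\exp(C16^K)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} based on Proposition \ref{prop}]
Put $\Psi(u)=u$ in case (i) and $\Psi(u)=u+\Phi(u)$ in case (ii). Fix an
integer $s\ge1$. Apply Lemma \ref{tr} to the sets in \eqref{goal}, and let
$f_s=h\chi_U$ with $h=s/\lambda\ge1$. Then
$$\int_X\Psi(f_s)\,d\mu\le\frac{3s^2}{cK}\cdot\frac{\Psi(h)}h.$$
The right side tends to $0$ as $K\to\infty$. In case (ii) this is because
$h\le s\exp(C16^K)$, so that $\Psi(h)/h=o(K)$. Choose $K=K(s)$ so that it is
at most $2^{-s}$.

Then $\mu\{f_s\ne0\}\le2^{-s}$, so at almost every point only finitely many
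$f_s$ are nonzero. Hence $f=\sup_sf_s$ satisfies
$\int\Psi(f)\,d\mu\le\sum_s\int\Psi(f_s)\,d\mu\le1$. For every $s$ we have
$\sup_N\mathcal M_Nf\ge s$ outside a set of measure $6e^{-s}$. Thus
$\sup_N\mathcal M_Nf=\infty$ a.e. Since each $\mathcal M_Nf$ is finite a.e.,
the theorem follows.
\end{proof}

The proposition reduces to its special case $\alpha=1$.

\begin{claim}\label{cl}
Proposition \ref{prop} holds for $a_n=n^d+\fl{\rho(n)}$.
\end{claim}

\begin{proof}[Proof of Proposition \ref{prop} based on Claim \ref{cl}]
Conditions \eqref{H} and \eqref{P} are preserved when $\rho$ is replaced by
$\rho/\alpha$. Let $E,F,\lambda$ be given by the claim for
$b_n=n^d+\fl{\rho(n)/\alpha}$, and note that $|a_n-\alpha b_n|\le\alpha+1$. Put
$$E'=\{\fl{\alpha y}:y\in E\},\qquad
F'=\{k\in\Z:\dist(k,\alpha F)\le\alpha+2\}.$$
If $y-b_n\in F$, then $\fl{\alpha y}-a_n\in F'$. Moreover $\#E'\ge c\,\#E$ and
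$\#F'\le C\,\#F$. So $E',F',\lambda$ satisfy \eqref{goal} for $(a_n)$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl}]
Let $G,G_i,B$ be as in \eqref{par}, and let $q,\kappa,\Lambda$ be given by
Lemma \ref{res} with $D=2B$. Choose $R$ so large that the monotonicity in
\eqref{H} holds on $[R/2,\infty)$ and
\begin{equation}\label{R}
R\rho'(R)\ge2dB^2,\qquad\rho'(R)\le\frac1{4^{K+1}q}.
\end{equation}
Under \eqref{P} we take $R=q^{3/\varepsilon}$, which is admissible for large
$K$ since $q>2B$.

Put $Z=R^d$, $Z_i=4^iZ$ and $\psi(z)=\rho(z^{1/d})$, so that
$a_n=n^d+\fl{\psi(n^d)}$. On $[Z/2,\infty)$ we have $\psi'>0$ and
\begin{equation}\label{mon}
z\psi'(z)\text{ is non-decreasing},\qquad
\sqrt z\,\psi'(z)\text{ is non-increasing}.
\end{equation}
Set
$$W=\frac1{\psi'(Z)}=\frac{dR^{d-1}}{\rho'(R)},\qquad Y=BW,\qquad
t(z)=Y\psi'(z).$$
From \eqref{R} we obtain
\begin{equation}\label{size}
Y\le\frac Z{2B},\qquad
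\frac W{2dz^{1-1/d}}\ge2q\quad\text{for }Z\le z\le Z_K.
\end{equation}
In particular $q+B+2\le W/2\le Z$. By \eqref{mon}, the numbers $T_i=t(Z_i)$
satisfy the assumptions of Lemma \ref{kak}. Let $\beta$, $H_i$ and $V_t$ be as
in that lemma, and define
$$F=\big\{k\in\Z\cap[0,Y):\ k\equiv\fl{\beta(k/Y)}+e\!\!\pmod q
\ \text{ for some integer }|e|\le4\big\}.$$
On a block, $\fl\beta$ takes at most two consecutive values. So the elements
$k\in F$ with $k/Y$ in a given block lie in at most $10$ residue classes, and
in an interval of length $W$. Therefore
\begin{equation}\label{F}
\#F\le20Y/q.
\end{equation}

We next find points at which the averages of $\chi_F$ are large. Fix $i<K$ and
a real $z\in[Z_i,Z_{i+1})$ such that $t=t(z)\in H_i$. Suppose that $y\in\Z$
satisfies
\begin{equation}\label{y}
0\le y-z-\psi(z)<q,\qquad y-\fl{\psi(z)}\in\Lambda-V_t\pmod q.
\end{equation}
We will show that for $N=\fl{z^{1/d}}$
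\begin{equation}\label{level}
M_N\chi_F(y)\ge\lambda:=\frac{\kappa Y}{384\,dqZG}.
\end{equation}
The point is that $\lambda$ does not depend on $i$.

Choose $v\in V_t$ with $y-\fl{\psi(z)}+v\in\Lambda$ modulo $q$. At least
$Bw_t(v)$ blocks meet the set $\{x:\fl{\pi_t(x)}=v\}$. Let $I$ be one of them.
Consider a positive integer $n$ such that
\begin{equation}\label{n}
x:=\frac{z-n^d}Y\text{ lies in the left half of }I,\qquad
n^d\equiv y-\fl{\psi(z)}+v\pmod q.
\end{equation}
We check that $k=y-a_n$ belongs to $F$. For $z-Y\le u\le z$, \eqref{mon} and
\eqref{size} give
$$0\le\psi'(u)-\psi'(z)\le\Big(\frac zu-1\Big)\psi'(z)\le\frac{\psi'(z)}B.$$
Integrating over $[n^d,z]$ and using $t\le B$, we get
\begin{equation}\label{lin}
tx\le\psi(z)-\psi(n^d)\le tx+1.
\end{equation}
Consequently
$$k-xY=\big(y-z-\psi(z)\big)+\big(\psi(z)-\fl{\psi(n^d)}\big)
\in[0,q+B+2)\subset[0,W/2).$$
Hence $k/Y\in I$ and $0\le\beta(k/Y)-\beta(x)\le1$. Since $\pi_t$ varies by at
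most $1$ on $I$, we also have $-1\le tx-\beta(x)-v<2$. Together with
\eqref{lin}, these bounds show that the integer
$$e=\fl{\psi(z)}-\fl{\psi(n^d)}-\fl{\beta(k/Y)}-v$$
lies in $(-3,5)$. By the congruence in \eqref{n},
$$k-\fl{\beta(k/Y)}=\big(y-n^d-\fl{\psi(z)}+v\big)+e\equiv e\pmod q.$$
Thus $k\in F$.

The first condition in \eqref{n} places $n$ in a half-open subinterval of
$(0,z^{1/d}]$. Its length is at least $W/(2dz^{1-1/d})$, which is at least $2q$
by \eqref{size}. By Lemma \ref{res}(b), at least $\kappa W/(4dqz^{1-1/d})$
integers $n$ satisfy \eqref{n}. Different blocks give different integers, and
all of them are at most $N$. Therefore
$$M_N\chi_F(y)\ge\frac{Bw_t(v)}{z^{1/d}}\cdot\frac{\kappa W}{4dqz^{1-1/d}}
\ge\frac{\kappa Y}{4dq\cdot Z_{i+1}\cdot24G_i}=\lambda,$$
which is \eqref{level}.

It remains to count the points $y$. The function $t(\cdot)$ maps
$[Z_i,Z_{i+1})$ onto $J_i$. For $z<z'$ in this interval, \eqref{mon} gives
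$$0<t(z)-t(z')\le t(z)\Big(1-\frac z{z'}\Big)\le\frac{T_i}{Z_i}(z'-z).$$
As $|H_i|\ge T_i/4$, the set $\{z\in[Z_i,Z_{i+1}):t(z)\in H_i\}$ has measure at
least $Z_i/4$. A maximal $q$-separated subset of it has at least $Z_i/(8q)$
points. Choose such a subset for each even $i<K$, and let $E$ be the set of all
$y$ which satisfy \eqref{y} for one of the chosen points $z$.

All the chosen points are $q$-separated and $\psi$ is increasing, so the
intervals $[z+\psi(z),z+\psi(z)+q)$ are disjoint. Each of them contains a
complete residue system modulo $q$. By Lemma \ref{res}(c) and Lemma \ref{kak},
it contains at least $qG_i/(32000\kappa)$ points of $E$. Since $Z_iG_i=ZG$ for
every $i$, we obtain
$$\#E\ge\frac K2\cdot\frac{ZG}{256000\,\kappa}.$$
With \eqref{level} and \eqref{F} this gives
$\lambda\,\#E\ge cKY/q\ge cK\,\#F/20$, and \eqref{goal} follows.

Finally, suppose that \eqref{P} holds. We have
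$$\frac1\lambda=\frac{384\,qGR\rho'(R)}{\kappa B}\le384\,qR
=384\,q^{1+3/\varepsilon}.$$
By Lemma \ref{res}(a) and \eqref{par}, $\log q\le C\log^2(2B)\le C16^K$. This
proves the bound for $1/\lambda$.
\end{proof}

Together with the known results, Theorem \ref{main} decides the $L^1$ question
for all nonnegative sublinear perturbations from a Hardy field.

\begin{corollary}
Suppose that $\rho\ge0$ belongs to a Hardy field and that $\rho(x)=o(x)$. Then
$n^d+\fl{\rho(n)}$ is not $L^1$-good for any integer $d\ge2$.
\end{corollary}

\begin{proof}
The functions $\rho$, $\rho'$ and $x\rho'(x)$ are eventually monotone, and
$\rho'\to0$. If $\rho$ is bounded, then $\fl{\rho(n)}$ is eventually constant,
and we use the theorem of \cite{BM,L1} that $n^d$ is not $L^1$-good. If
$x\rho'(x)\to\infty$, then \eqref{H} holds and Theorem \ref{main} applies.

In the remaining case $\rho\to\infty$ and $0<\rho'(x)\le C/x$ for large $x$.
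For each large integer $k$ we then have $\fl\rho=k$ on an interval
$[x_k,e^{1/C}x_k)$, where $x_k\to\infty$. Fix a prime $p\equiv1\pmod d$. The
values $n^d$ are not uniformly distributed modulo $p$, so there is a $p$-th
root of unity $\zeta\ne1$ with $\Gamma=p^{-1}\sum_{n=1}^p\zeta^{n^d}\ne0$. The
average of $\zeta^{a_n}$ over the $k$-th interval is $\Gamma\zeta^k+o(1)$,
which has no limit. Hence $N^{-1}\sum_{n\le N}\zeta^{a_n}$ has no limit either,
and the averages \eqref{avg} diverge for the rotation on $\Z/p\Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKQW} M. Boshernitzan, G. Kolesnik, A. Quas and M. Wierdl,
{\it Ergodic averaging sequences}, J. Anal. Math. {\bf 95}, 63--103, (2005).

\bibitem{Bo} J. Bourgain, {\it Pointwise ergodic theorems for arithmetic sets},
Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 69}, 5--45, (1989).

\bibitem{BM} Z. Buczolich and R. D. Mauldin, {\it Divergent square averages},
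Ann. of Math. {\bf 171}, 1479--1530, (2010).

\bibitem{BCK} W. Burstein, L. Catani and B. Krause, {\it Pointwise convergence
of random ergodic averages at the $L^1$ endpoint}, Preprint: arXiv:2610.04106.

\bibitem{Ch} M. Christ, {\it A weak type $(1,1)$ inequality for maximal
averages over certain sparse sequences}, Preprint: arXiv:1108.5664.

\bibitem{Co} A. C\'ordoba, {\it The Kakeya maximal function and the spherical
summation multipliers}, Amer. J. Math. {\bf 99}, 1--22, (1977).

\bibitem{IR} K. Ireland and M. Rosen, {\it A classical introduction to modern
number theory}, Second edition, Springer, New York, (1990).

\bibitem{Ke} U. Keich, {\it On $L^p$ bounds for Kakeya maximal functions and
the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. {\bf 31}, 213--221,
(1999).

\bibitem{KS} B. Krause and Y.-C. Sun, {\it Quantitative convergence for sparse
ergodic averages in $L^1$}, Preprint: arXiv:2504.12510.

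\bibitem{L0} P. LaVictoire, {\it An $L^1$ ergodic theorem for sparse random
subsequences}, Math. Res. Lett. {\bf 16}, 849--859, (2009).

\bibitem{L1} P. LaVictoire, {\it Universally $L^1$-bad arithmetic sequences},
J. Anal. Math. {\bf 113}, 241--263, (2011).

\bibitem{L2} P. LaVictoire, {\it Pointwise convergence for subsequences of
weighted averages}, Colloq. Math. {\bf 124}, 157--168, (2011).

\bibitem{Mi} M. Mirek, {\it Weak type $(1,1)$ inequalities for discrete rough
maximal functions}, J. Anal. Math. {\bf 127}, 247--281, (2015).

\bibitem{RW} J. M. Rosenblatt and M. Wierdl, {\it Pointwise ergodic theorems
via harmonic analysis}, in: Ergodic theory and its connections with harmonic
analysis, London Math. Soc. Lecture Note Ser. {\bf 205}, 3--151, Cambridge
Univ. Press, (1995).

\bibitem{Sa} E. Sawyer, {\it Families of plane curves having translates in a
set of measure zero}, Mathematika {\bf 34}, 69--76, (1987).

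\bibitem{STW} A. Seeger, T. Tao and J. Wright, {\it Singular maximal functions
and Radon transforms near $L^1$}, Amer. J. Math. {\bf 126}, 607--647, (2004).

\bibitem{UZ} R. Urban and J. Zienkiewicz, {\it Weak type $(1,1)$ estimates for
a class of discrete rough maximal functions}, Math. Res. Lett. {\bf 14},
649--659, (2007).

\end{thebibliography}
\end{document}
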